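\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathop{\mathbf{E}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Dcc}{\mathsf{D}}
\newcommand{\Rcc}{\mathsf{R}}
\newcommand{\Ncc}{\mathsf{N}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\disc}{\mathsf{disc}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\title{Multiparty Communication Complexity is NP-Hard to Approximate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

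\begin{abstract}
We show that number-on-forehead communication complexity is $\NP$-hard to approximate within any function of the optimum. For every $k\ge 3$ and $\delta>0$, given the table of a total $k$-party function $f$, it is $\NP$-hard to distinguish
\[\Dcc(f)\le 7 \qquad\text{from}\qquad \disc(f)\le\delta,\]
where $\Dcc(f)$ is the deterministic communication complexity of $f$ and $\disc(f)$ is its discrepancy over cylinder intersections. Consequently, unless $\mathsf{P}=\NP$, no efficiently computable parameter can even tell bounded from unbounded cost, whether protocols are deterministic, nondeterministic or randomized. With two players the corresponding gap problem is solvable in polynomial time.
\end{abstract}

\section{Introduction}

If a function is written out in full, can one efficiently work out how much communication it needs? Yao \cite{Yao} asked this for two players in the paper that introduced communication complexity. We answer the question for three or more players, in the number-on-forehead model of Chandra, Furst and Lipton \cite{CFL} (see \cite{KN,RY} for background). In this model, $k$ players want to evaluate a total function $f:\calX_1\times\cdots\times\calX_k\to\{0,1\}$, and player $i$ sees every input except the $i$-th. We write $\Dcc(f)$, $\Ncc(f)$ and $\Rcc(f)$ for the deterministic, nondeterministic and public-coin randomized complexity of $f$. Our algorithms receive the entire table of $f$, and their running time is measured in the size of that table.

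Lower bounds in this model have consequences for circuits and branching programs \cite{BNS}, and they are notoriously hard to prove. It is natural to look for a tractable parameter that plays the role which rank plays for two players. We first review what is known in that case.

\subparagraph*{Connections to the Two-Party Problem.}
Lund and Yannakakis \cite{LY} proved that two-party nondeterministic complexity is $\NP$-hard to approximate. Kushilevitz and Weinreb \cite{KW} proved hardness for deterministic complexity under cryptographic assumptions. Yao's original question was answered only recently, by Hirahara, Ilango and Loff and by Gaspers, He and Mackenzie.

\begin{theorem}[\cite{HIL,GHM}]\label{thm:two-party}
Given the table of a two-party function $f$ and an integer $c$, it is $\NP$-hard to decide whether $\Dcc(f)\le c$.
\end{theorem}

Here $c$ has to grow with the table. A two-party function with $\Dcc(f)\le c$ has at most $2^{2^c}$ distinct rows and columns, so for fixed $c$ the problem can be solved in polynomial time. Moreover, adding a third player with a dummy input makes the function trivial, since that player sees everything that matters. We know of no earlier hardness result for the number-on-forehead complexity of total functions.

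We show that with three players the problem is already hard at constant cost, and with an arbitrarily large gap. The hard side of the gap is expressed using the discrepancy $\disc(f)$ of Babai, Nisan and Szegedy \cite{BNS}, whose definition appears in Section~\ref{sec:prelim}. Up to an additive constant, $\log(1/\disc(f))$ is a lower bound on each of $\Dcc(f)$, $\Ncc(f)$ and $\Rcc(f)$.

\begin{theorem}[Main Theorem]\label{thm:main}
For every $k\ge3$ and every $\delta>0$, it is $\NP$-hard to distinguish the following two cases, given the table of a total $k$-party function $f$:
\begin{enumerate}
\item $\Dcc(f)\le 7$;
\item $\disc(f)\le\delta$.
\end{enumerate}
\end{theorem}

A protocol of constant cost is a witness of polynomial size. Hence deciding whether $\Dcc(f)\le c$ is $\NP$-complete for all fixed $k\ge 3$ and $c\ge7$.

\subparagraph*{Connections to Lower Bound Methods.}
Several two-party lower bound methods can be evaluated efficiently. The rank of a family of functions is bounded exactly when its deterministic complexity is bounded, and the same holds for nondeterministic complexity. Two-party discrepancy can be approximated within a constant factor by semidefinite programming, as a consequence of Grothendieck's inequality \cite{LS}. With more players, the discrepancy \emph{under the uniform distribution} is still determined, up to a power depending on $k$, by an efficiently computable quantity \cite{BNS,CT,Raz00}. Theorem~\ref{thm:main} shows that nothing of this kind exists for the complexity measures themselves, or for discrepancy under the best distribution.

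\begin{corollary}\label{cor}
Let $k\ge3$, and let $\mathsf M$ be any of $\Dcc$, $\Ncc$, $\Rcc$ and $\log(1/\disc)$. Unless $\mathsf P=\NP$, there is no polynomial-time computable parameter $\Phi\geq 0$ such that a family of $k$-party functions has bounded $\Phi$ if and only if it has bounded $\mathsf M$. In particular, there is no nondecreasing function $h$ for which a polynomial-time algorithm always outputs a number between $\mathsf M(f)$ and $h(\mathsf M(f))$.
\end{corollary}

\subparagraph*{Other Related Work.}
H{\aa}stad's theorem on linear equations \cite{Hastad} implies that it is hard to estimate the correlation of a weighted three-dimensional tensor with product functions. That does not give Theorem~\ref{thm:main}, for three reasons: the tensor is only partially defined, the intended strategy errs on some entries, and each prover sees one input rather than two. Linial, Pitassi and Shraibman \cite{LPS} relate the number-on-forehead complexity of high-dimensional permutations to Ramsey-type coloring problems. The gap between deterministic and randomized protocols in this model was studied in \cite{BDPW,KLM}. Giving one player access to all the data, but not to a pointer into it, is a familiar device \cite{NW}.

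\subparagraph*{Techniques.}
We reduce from Label Cover, starting with a version of H{\aa}stad's three-query long code test \cite{Hastad} over $\Z_4$. For an edge with projection $\pi$, three provers receive vectors $a,b,c$ with the promise that $a+b\circ\pi-c$ lies either in $\{0,1\}^r$ or in $\{2,3\}^r$. They must decide which. Provers who know a satisfying labeling read one coordinate each and never err, even though both cases are noisy.

The work lies in turning this promise problem into a total number-on-forehead function. We give Alice a long array of queries $a$, give Bob an array of queries $b$, and show both of them a position $z$. Charlie sees the two arrays but not $z$. He can check the promise at all positions at once, which makes the function total. He can also recover a query $c$ that is common to all positions, which lets him act as the third prover. Since he does not know $z$, a short message from him cannot carry the answer.

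Many queries for the same edge would reveal $\pi$ to Alice, and the test would then be easy to pass. We therefore hide the real queries among blanks and decoys, in the spirit of the miss/confuse games of Feige and Kilian \cite{FK} and of anchoring \cite{BVY}. One difficulty remains: Alice's answer at position $z$ may depend on her whole array. The next lemma says that, for a typical pair of positions, this gives her nothing that the Fourier analysis can detect.

\begin{lemma}\label{lem:context}
Let $\Gamma$ be an abelian group of order $K\ge2$, let $0<\rho<1$, and let $m\ge4$ be a perfect square. Let $X=(X_1,\ldots,X_m)$ have independent entries, each equal to $\bot$ with probability $1-\rho$ and uniform in $\Gamma$ otherwise. Let $A_1,\ldots,A_m$ be $\{0,1\}$-valued functions of $X$. For $z\ne z'$ and $a,a'\in\Gamma$, put
\[\bar A_{zz'}(a,a'):=\E[A_zA_{z'}\mid X_z=a,\ X_{z'}=a'],\qquad
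S_{zz'}:=\sum_{\chi}\Big|\E_{a,a'}\big[\bar A_{zz'}(a,a')\,\overline{\chi(a)}\,\chi(a')\big]\Big|,\]
where $\chi$ ranges over the characters of $\Gamma$ and $a,a'$ are independent and uniform. Then
\[\E_{z\ne z'}\big[\max\{S_{zz'}-1,0\}\big]\le 6K^3\rho^{-2}m^{-1/4}.\]
\end{lemma}

If each $A_z$ depended only on $X_z$, Parseval's identity would give $S_{zz'}\le1$. For an arbitrary bounded function of two variables it gives only $\sqrt K$, which is useless for decoding a label. To prove the lemma, we condition on a few entries and answers, so that the answers become nearly pairwise independent. This is the pinning argument of Montanari \cite{Montanari} and of Raghavendra and Tan \cite{RT}. The conditioning reveals little information, so by sub-additivity of entropy a typical entry keeps almost its original distribution. This last step is the one used to single out a coordinate in parallel repetition \cite{Raz98} and in composition theorems for communication \cite{Iyer}.

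\subparagraph*{Organization.}
Section~\ref{sec:prelim} collects the definitions and known results that we use. Lemma~\ref{lem:context} is proved in Section~\ref{sec:lemma}, and Section~\ref{sec:main} contains the proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor}.

\section{Preliminaries}\label{sec:prelim}

We write $[n]=\{1,\ldots,n\}$, and $\log$ has base $2$. In a protocol the players write bits on a shared blackboard, and the last bit is the output. Randomized protocols err with probability at most $1/3$. The sets $\calX_i$ may have different sizes. Duplicating inputs preserves both cases of Theorem~\ref{thm:main}, so the theorem also holds when all inputs are bit strings of a common length.

\begin{definition}[Discrepancy]
A \emph{cylinder intersection} is a product $\varphi=\varphi_1\cdots\varphi_k$ of $\{0,1\}$-valued functions on $\calX_1\times\cdots\times\calX_k$, where $\varphi_i$ does not depend on the $i$-th input. For a distribution $\mu$ on inputs,
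\[\disc_\mu(f):=\max_\varphi\Big|\E_\mu\big[(-1)^{f}\varphi\big]\Big|,\qquad\text{and}\qquad \disc(f):=\min_\mu\disc_\mu(f).\]
\end{definition}

The measure $\Ncc(f)$ is the logarithm of the least number of cylinder intersections whose union is $f^{-1}(1)$, or $0$ if that set is empty. A deterministic protocol of cost $c$ partitions the inputs into at most $2^c$ cylinder intersections, which leads to the following standard bounds.

\begin{fact}[\cite{BNS,KN}]\label{fact:disc}
If $\mathsf M$ is any of $\Dcc$, $\Ncc$, $\Rcc$ and $\log(1/\disc)$, then
\[\log(1/\disc(f))-2\le \mathsf M(f)\le\Dcc(f).\]
\end{fact}

Entropy $H$ and mutual information $I$ are measured in nats, and $P_{U\mid\Omega}$ denotes the law of $U$ given $\Omega$. We need sub-additivity and Pinsker's inequality in the following forms.

\begin{fact}\label{fact:subadd}
If $X_1,\ldots,X_m$ are independent, then $\sum_z I(X_z;\Omega)\le H(\Omega)$.
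\end{fact}

\begin{fact}\label{fact:pinsker}
For any finitely supported $U,V,\Omega$,
\[\E_\Omega\|P_{U\mid\Omega}-P_U\|_1\le\sqrt{2I(U;\Omega)},\qquad
\E_\Omega\|P_{UV\mid\Omega}-P_{U\mid\Omega}\times P_{V\mid\Omega}\|_1\le\sqrt{2I(U;V\mid\Omega)}.\]
\end{fact}

The \emph{maximal correlation} of a pair $(U,V)$ is the least $\gamma$ such that $|\Cov(\phi(U),\psi(V))|\le\gamma\sqrt{\Var\phi(U)\Var\psi(V)}$ for all real functions $\phi,\psi$.

\begin{fact}[\cite{Witsenhausen}]\label{fact:maxcor}
If $(U_1,V_1),\ldots,(U_n,V_n)$ are independent copies of $(U,V)$, then the pair $((U_1,\ldots,U_n),(V_1,\ldots,V_n))$ has the same maximal correlation as $(U,V)$.
\end{fact}

Our hardness comes from Label Cover. An instance consists of a simple bipartite graph $(V,U,E)$ and a map $\pi_e:[r]\to[\ell]$ for each edge $e=(v,u)$. A labeling $\lambda$ gives each $v\in V$ a label in $[r]$ and each $u\in U$ a label in $[\ell]$. It satisfies $e$ if $\pi_e(\lambda(v))=\lambda(u)$. The \emph{value} of the instance is the largest fraction of edges satisfied by a labeling. The next statement combines the PCP theorem with parallel repetition.

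\begin{theorem}[\cite{AS,ALMSS,Raz98}]\label{thm:lc}
There is an absolute constant $\kappa>0$ such that, for every $t\ge1$, a 3SAT formula of size $n$ can be mapped in time $n^{O(t)}$ to a Label Cover instance with $r=7^t$ and $\ell=2^t$. The value is $1$ if the formula is satisfiable, and at most $2^{-\kappa t}$ otherwise.
\end{theorem}

Finally, the characters of $\Z_4^r$ are $\chi_\alpha(a)=\mathrm{i}^{\sum_j\alpha_ja_j}$ for $\alpha\in\Z_4^r$, and likewise for $\Z_4^\ell$. We write $|\alpha|$ for the number of nonzero entries of $\alpha$, and call $\alpha$ \emph{odd} if $\sum_j\alpha_j$ is odd. For $\pi:[r]\to[\ell]$, define $\pi(\alpha)\in\Z_4^\ell$ by $\pi(\alpha)_i=\sum_{j\in\pi^{-1}(i)}\alpha_j$. Then $\chi_\alpha(b\circ\pi)=\chi_{\pi(\alpha)}(b)$ for all $b\in\Z_4^\ell$. If $\alpha$ is odd then so is $\pi(\alpha)$, and in particular $\pi(\alpha)\ne0$.

\section{Proof of Lemma~\ref{lem:context}}\label{sec:lemma}

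Let $W_z:=(X_z,A_z)$. This variable takes at most $2K+2$ values, so its entropy is at most $h:=\ln(2K+2)\le K^2$. We first find the information to condition on.

\begin{claim}\label{claim:pinning}
There is a random variable $\Omega$, determined by $X$, such that
\[\E_{z\ne z'}I(W_z;W_{z'}\mid\Omega)\le\frac{2h}{\sqrt m}\qquad\text{and}\qquad\E_zI(X_z;\Omega)\le\frac h{\sqrt m}.\]
\end{claim}

\begin{proof}
Let $z,z_1,z_2,\ldots$ be independent uniform positions, and put
\[h_i:=\E_{z,z_1,\ldots,z_i}H(W_z\mid W_{z_1},\ldots,W_{z_i}).\]
These numbers lie in $[0,h]$, so $h_i-h_{i+1}\le h/\sqrt m$ for some $0\le i<\sqrt m$. Now
\[h_i-h_{i+1}=\E_{z,z_1,\ldots,z_{i+1}} I(W_z;W_{z_{i+1}}\mid W_{z_1},\ldots,W_{z_i}).\]
We can therefore fix $z_1,\ldots,z_i$ so that $\Omega:=(W_{z_1},\ldots,W_{z_i})$ satisfies $\E_{z,z'}I(W_z;W_{z'}\mid\Omega)\le h/\sqrt m$ for independent $z,z'$. Mutual information is non-negative, so conditioning on $z\ne z'$ costs a factor of at most $2$. For the second bound, $H(\Omega)\le h\sqrt m$, and Fact~\ref{fact:subadd} applies.
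\end{proof}

Define two functions of $\Omega$:
\[d_{zz'}:=\|P_{W_zW_{z'}\mid\Omega}-P_{W_z\mid\Omega}\times P_{W_{z'}\mid\Omega}\|_1,\qquad d_z:=\|P_{X_z\mid\Omega}-P_{X_z}\|_1.\]
Claim~\ref{claim:pinning}, Fact~\ref{fact:pinsker} and concavity of the square root give
\begin{equation}\label{eq:tv}
\E_{z\ne z'}\E_\Omega d_{zz'}\le 2Km^{-1/4}\qquad\text{and}\qquad\E_z\E_\Omega d_z\le2Km^{-1/4}.
\end{equation}

For a character $\chi$, let $\phi_z^\chi:=\rho^{-1}\overline{\chi(X_z)}A_z$ if $X_z\ne\bot$, and $\phi_z^\chi:=0$ otherwise. This is a function of $W_z$, of modulus at most $1/\rho$. For $z\neq z'$, the entries $X_z$ and $X_{z'}$ are independent, so
\[\E_{a,a'}\big[\bar A_{zz'}(a,a')\overline{\chi(a)}\chi(a')\big]=\E\big[\phi_z^\chi\,\overline{\phi_{z'}^\chi}\big].\]
Put $g_z^\chi:=\E[\phi_z^\chi\mid\Omega]$. The conditional expectation of $\phi_z^\chi\overline{\phi_{z'}^\chi}$ given $\Omega$ is within $\rho^{-2}d_{zz'}$ of $g_z^\chi\overline{g_{z'}^\chi}$. Summing over the $K$ characters,
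\begin{equation}\label{eq:S}
S_{zz'}\le K\rho^{-2}\E_\Omega d_{zz'}+\frac12\E_\Omega\sum_\chi\big(|g_z^\chi|^2+|g_{z'}^\chi|^2\big).
\end{equation}

Next, fix $z$ and a value of $\Omega$, and define $\xi:\Gamma\to[0,K/\rho]$ by
\[\xi(a):=\frac K\rho\Pr[X_z=a,\ A_z=1\mid\Omega].\]
Then $g_z^\chi=\E_a[\xi(a)\overline{\chi(a)}]$. Since $\Pr[X_z=a]=\rho/K$, we also have $\xi(a)\le1+Kd_z/\rho$. It follows that
\[\xi(a)^2\le1+\max\{\xi(a)-1,0\}\cdot(\xi(a)+1)\le1+2K^2\rho^{-2}d_z.\]
By Parseval's identity, $\sum_\chi|g_z^\chi|^2=\E_a\xi(a)^2\le1+2K^2\rho^{-2}d_z$. Substituting into \eqref{eq:S},
\[\max\{S_{zz'}-1,0\}\le K^2\rho^{-2}\E_\Omega[d_{zz'}+d_z+d_{z'}].\]
Averaging over $z\ne z'$ and applying \eqref{eq:tv} completes the proof. \qed

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

Most of the proof concerns three players; further players are added at the end. Fix $0<\eps<1$ and a Label Cover instance with $r\ge\max\{\ell,2\}$. Set
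\[\Gamma:=\Z_4^r,\qquad\Lambda:=\Z_4^\ell,\qquad K:=4^r,\qquad\rho:=\sqrt\eps/K,\]
and let $m$ be the least perfect square that is at least $6^4K^{20}\eps^{-6}$. This choice ensures that
\begin{equation}\label{eq:params}
6K^3\rho^{-2}m^{-1/4}\le\sqrt\eps,\qquad\frac1{\rho^2m}\le\sqrt\eps,\qquad K\rho^{-2}e^{-\rho^2m/2}\le\frac{2K}{\rho^4m}\le\eps^{1/4}.
\end{equation}
We will construct a three-party function $F$ with $\Dcc(F)\le7$ if the value of the instance is $1$, and with $\disc(F)\le3\eps^{1/4}$ if the value is at most $\eps$.

\subparagraph*{The function.}
The three inputs are
\[x=(v,X)\in V\times(\Gamma\cup\{\bot\})^m,\qquad y=(u,Y)\in U\times(\Lambda\cup\{\bot\})^m,\qquad z\in[m].\]
Alice sees $(x,z)$, Bob sees $(y,z)$, and Charlie sees $(x,y)$. A position $z$ is \emph{shared} if $X_z\ne\bot$ and $Y_z\ne\bot$. A vector in $\Gamma$ is \emph{low} if it lies in $\{0,1\}^r$, and \emph{high} if it lies in $\{2,3\}^r$.

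If $e=(v,u)$ is an edge, we call $c\in\Gamma$ an \emph{offset} of $(x,y)$ if, for every shared position $z$, the vector $X_z+Y_z\circ\pi_e-c$ is low or high. If $(v,u)$ is not an edge, there are no offsets. When an offset exists, $c(x,y)$ denotes the lexicographically first one. We define $F(x,y,z):=1$ if an offset exists, $z$ is shared, and
\[X_z+Y_z\circ\pi_e-c(x,y)\quad\text{is high}.\]
In all other cases $F(x,y,z):=0$. The table of $F$ has at most $|V|\,|U|\,m\,(K+1)^{2m}$ entries, and each can be computed in time polynomial in $K$, $m$ and the size of the instance.

\begin{claim}\label{claim:complete}
If the value of the instance is $1$, then $\Dcc(F)\le7$.
\end{claim}

\begin{proof}
The players agree in advance on a labeling $\lambda$ that satisfies every edge. Charlie writes coordinate $\lambda(v)$ of $c(x,y)$, or $\bot$ if there is no offset. Alice writes coordinate $\lambda(v)$ of $X_z$, or $\bot$ if $X_z=\bot$. Each message has five possible values and takes three bits.

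If either message is $\bot$, or if $Y_z=\bot$, Bob outputs $0$. Otherwise he adds coordinate $\lambda(u)$ of $Y_z$ to Alice's message and subtracts Charlie's. Since $\pi_e(\lambda(v))=\lambda(u)$, the result is coordinate $\lambda(v)$ of $X_z+Y_z\circ\pi_e-c(x,y)$. This vector is low or high, so one coordinate decides which, and Bob outputs the answer.
\end{proof}

\subparagraph*{The hard distribution.}
From now on, suppose that the value of the instance is at most $\eps$. For an edge $e$ and $c\in\Gamma$, let $\tau_{e,c}$ be the law of the pair $(a,b)$ obtained as follows. Pick $b\in\Lambda$, $\eta\in\{0,1\}^r$ and $s\in\{0,1\}$ independently and uniformly, and set
\begin{equation}\label{eq:test}
a:=c-b\circ\pi_e+\eta+2s\one,
\end{equation}
where $\one$ is the all-ones vector. Thus $a+b\circ\pi_e-c$ is low if $s=0$ and high if $s=1$. Writing $\tau_{e,c}(a)$ for the marginal probability of $a$, we dilute this distribution by defining, for $a\in\Gamma$ and $b\in\Lambda$,
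\begin{align*}
\nu_{e,c}(a,b)&:=\rho^2\tau_{e,c}(a,b),&\nu_{e,c}(a,\bot)&:=\rho/K-\rho^2\tau_{e,c}(a),\\
\nu_{e,c}(\bot,b)&:=(\rho-\rho^2)/|\Lambda|,&\nu_{e,c}(\bot,\bot)&:=(1-\rho)^2.
\end{align*}
These numbers sum to $1$, and they are non-negative because $\rho\le1/K$. Under $\nu_{e,c}$, each of the two components is $\bot$ with probability $1-\rho$ and uniform otherwise. In particular, \emph{the two marginals do not depend on $e$ or $c$}.

Now choose an edge $e=(v,u)$ and a vector $c\in\Gamma$ independently and uniformly. Draw the pairs $(X_z,Y_z)$, for $z\in[m]$, independently from $\nu_{e,c}$, and set $x=(v,X)$ and $y=(u,Y)$. Unless indicated otherwise, probabilities and expectations refer to this experiment. Given $e$ and $c$, each position is shared with probability $\rho^2$. The hard distribution $\mu$ is the law of $(x,y,z)$ for an independent uniform $z$, conditioned on $z$ being shared.

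For a shared position $z$, let $\eta_z$ and $s_z$ be the values in \eqref{eq:test}, and put $\sigma_z:=(-1)^{s_z}$. For other positions put $\sigma_z:=0$. The vectors $c$ and $c+2\cdot\one$ are always offsets of $(x,y)$, and usually there are no others.

\begin{claim}\label{claim:offset}
With probability at least $1-Ke^{-\rho^2m/2}$, the only offsets are $c$ and $c+2\cdot\one$.
\end{claim}

\begin{proof}
Fix $d\in\Gamma\setminus\{0,2\cdot\one\}$. If $c+d$ is an offset, then $\eta_z-d$ is low or high for every shared $z$. Let $\eta\in\{0,1\}^r$ be uniform, and consider the bits $t_j$ indicating whether $\eta_j-d_j\in\{2,3\}$. They are independent. If $d_j$ is odd then $t_j$ is uniform, and if $d_j$ is even then $t_j=d_j/2$.

If some $d_j$ is odd, then since $r\ge2$, the bits all agree with probability at most $1/2$. If every $d_j$ is even, they never all agree, by the choice of $d$. So each position independently rules out $c+d$ with probability at least $\rho^2/2$. A union bound over $d$ finishes the proof.
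\end{proof}

\subparagraph*{Removing Charlie.}
Fix a cylinder intersection $\varphi=A(x,z)B(y,z)C(x,y)$, and abbreviate $A_z:=A(x,z)$ and $B_z:=B(y,z)$. When the event of Claim~\ref{claim:offset} holds, we have $(-1)^{F(x,y,z)}=\pm\sigma_z$ for all shared $z$, with a sign that does not depend on $z$. As $C$ does not depend on $z$ either, \eqref{eq:params} gives
\begin{equation}\label{eq:first}
\Big|\E_\mu[(-1)^F\varphi]\Big|\le\rho^{-2}\,\E\Big|\E_z[\sigma_zA_zB_z]\Big|+\eps^{1/4}.
\end{equation}
For $z\ne z'$, define
\[Q_{zz'}:=\E\big[\sigma_z\sigma_{z'}A_zA_{z'}B_zB_{z'}\ \big|\ z\text{ and }z'\text{ are shared}\big].\]
We apply Cauchy--Schwarz as in \cite{BNS}, and separate the terms with $z=z'$:
\begin{equation}\label{eq:cs}
\Big(\rho^{-2}\,\E\Big|\E_z[\sigma_zA_zB_z]\Big|\Big)^2\le\frac1{\rho^2m}+\E_{z\ne z'}|Q_{zz'}|\le\sqrt\eps+\E_{z\ne z'}|Q_{zz'}|.
\end{equation}

\subparagraph*{Separating the two arrays.}
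For $a,a'\in\Gamma$ and $b,b'\in\Lambda$, let
\begin{align*}
\bar A_{v,zz'}(a,a')&:=\E\big[A((v,X),z)\,A((v,X),z')\mid X_z=a,\ X_{z'}=a'\big],\\
\bar B_{u,zz'}(b,b')&:=\E\big[B((u,Y),z)\,B((u,Y),z')\mid Y_z=b,\ Y_{z'}=b'\big].
\end{align*}
In these two expressions the vertex is fixed, and the remaining entries of the array are drawn independently from the corresponding marginal of $\nu_{e,c}$. Those marginals do not depend on $e$ or $c$, so neither do the two functions. Put
\[Q'_{zz'}:=\E\big[(-1)^{s+s'}\bar A_{v,zz'}(a,a')\,\bar B_{u,zz'}(b,b')\big],\]
where $e=(v,u)$ and $c$ are uniform, and $(a,b,\eta,s)$ and $(a',b',\eta',s')$ are two independent draws from \eqref{eq:test} with the same $e$ and $c$.

\begin{claim}\label{claim:decouple}
For all $z\ne z'$, we have $|Q_{zz'}-Q'_{zz'}|\le\sqrt\eps$.
\end{claim}

\begin{proof}
We first show that $\nu_{e,c}$ has maximal correlation at most $4K\rho$. Take real functions $\phi,\psi$ of the two components. After subtracting constants, we may assume $\phi(\bot)=\psi(\bot)=0$. Then both $|\E[\phi\psi]|$ and $|\E\phi\cdot\E\psi|$ are at most $\rho^2\|\phi\|_\infty\|\psi\|_\infty$. The variance of $\phi$ is half the expected squared difference of its values at two independent samples, so
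\[\Var\phi\ge(1-\rho)\frac\rho K\|\phi\|_\infty^2\ge\frac\rho{2K}\|\phi\|_\infty^2.\]
The same bound holds for $\psi$, because $|\Lambda|\le K$. Hence $|\Cov(\phi,\psi)|\le4K\rho\sqrt{\Var\phi\Var\psi}$.

Now condition on $e$, $c$ and the entries at the shared positions $z,z'$. This fixes $\sigma_z\sigma_{z'}$. The other $m-2$ pairs of entries are independent draws from $\nu_{e,c}$. The product $A_zA_{z'}$ is a $\{0,1\}$-valued function of their first components, and $B_zB_{z'}$ is a $\{0,1\}$-valued function of their second components. Each has variance at most $1/4$, so by Fact~\ref{fact:maxcor} their covariance is at most $K\rho=\sqrt\eps$ in absolute value. Their means are $\bar A_{v,zz'}(X_z,X_{z'})$ and $\bar B_{u,zz'}(Y_z,Y_{z'})$. Averaging over the conditioning proves the claim.
\end{proof}

\subparagraph*{Decoding a labeling.}
This is the only step that uses the value of the instance.

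\begin{claim}\label{claim:decode}
$\E_{z\ne z'}|Q'_{zz'}|\le2\sqrt\eps$.
\end{claim}

\begin{proof}
Fix $z\ne z'$, and drop them from the subscripts of $\bar A$ and $\bar B$. Define
\[\widehat A_v(\alpha):=\E_{a,a'}\big[\bar A_v(a,a')\overline{\chi_\alpha(a)}\chi_\alpha(a')\big],\qquad
\widehat B_u(\beta):=\E_{b,b'}\big[\bar B_u(b,b')\overline{\chi_\beta(b)}\chi_\beta(b')\big],\]
with independent uniform arguments. These are some of the Fourier coefficients of $\bar A_v$ and $\bar B_u$. In particular $\sum_\beta|\widehat B_u(\beta)|^2\le1$.

Expand $\bar A_v(a,a')$ in the characters $\chi_\alpha(a)\chi_{\alpha'}(a')$ and substitute \eqref{eq:test}. Averaging over $c$ removes all terms except those with $\alpha'=-\alpha$, whose coefficients are the numbers $\widehat A_v(\alpha)$. For these terms,
\[\chi_\alpha(a-a')=\chi_{\pi_e(\alpha)}(b'-b)\cdot\chi_\alpha(\eta-\eta')\cdot(-1)^{(s+s')\sum_j\alpha_j}.\]
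After multiplication by $(-1)^{s+s'}$, averaging over $s,s'$ keeps exactly the odd $\alpha$. Therefore
\[Q'_{zz'}=\E_{e}\sum_{\alpha\text{ odd}}\widehat A_v(\alpha)\,\widehat B_u(\pi_e(\alpha))\,\Big|\E_\eta\chi_\alpha(\eta)\Big|^2.\]
Moreover, $|\E_\eta\chi_\alpha(\eta)|^2=\prod_j|(1+\mathrm i^{\alpha_j})/2|^2\le2^{-|\alpha|}$.

Let $S_{v,zz'}:=\sum_\alpha|\widehat A_v(\alpha)|$ and $w_v(\alpha):=|\widehat A_v(\alpha)|/\max\{S_{v,zz'},1\}$. The weights $w_v(\alpha)$ sum to at most $1$, and $\sum_\alpha(|\widehat A_v(\alpha)|-w_v(\alpha))=\max\{S_{v,zz'}-1,0\}$. Using $|\widehat B_u|\le1$ and then Cauchy--Schwarz,
\begin{equation}\label{eq:split}
|Q'_{zz'}|\le\E_e\max\{S_{v,zz'}-1,0\}+\bigg(\E_e\sum_{\alpha\text{ odd}}4^{-|\alpha|}\,w_v(\alpha)\,|\widehat B_u(\pi_e(\alpha))|^2\bigg)^{1/2}.
\end{equation}

To bound the last term, label the vertices independently at random. A vertex $v\in V$ picks $\alpha$ with probability $w_v(\alpha)$, and takes a uniform element of the support of $\alpha$ as its label. A vertex $u\in U$ picks $\beta$ with probability $|\widehat B_u(\beta)|^2$, and takes a uniform element of the support of $\beta$. A vertex that picks the zero vector, or picks nothing, gets an arbitrary label.

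Suppose that the endpoints of $e$ pick an odd $\alpha$ and $\beta=\pi_e(\alpha)$. Then $\beta\ne0$, and every element of its support has a preimage under $\pi_e$ in the support of $\alpha$. So $e$ is satisfied with probability at least $1/|\alpha|\ge4^{-|\alpha|}$. The quantity under the square root in \eqref{eq:split} is therefore at most the expected fraction of satisfied edges, which is at most $\eps$.

Finally, average \eqref{eq:split} over $z\ne z'$. For each $v$, Lemma~\ref{lem:context} applies to the functions $X\mapsto A((v,X),z)$. Together with \eqref{eq:params}, it bounds the average of the first term by $\sqrt\eps$.
\end{proof}

By Claims~\ref{claim:decouple} and~\ref{claim:decode}, the right side of \eqref{eq:cs} is at most $4\sqrt\eps$. Then \eqref{eq:first} yields
\[\disc_\mu(F)\le3\eps^{1/4}.\]
Given $\delta$, take $\eps=2^{-\kappa t}$ in Theorem~\ref{thm:lc}, with $t$ a constant large enough that $3\eps^{1/4}\le\delta$. Then $K$ and $m$ are constants, and the table of $F$ can be produced in polynomial time. This proves Theorem~\ref{thm:main} for $k=3$.

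\subparagraph*{More players.}
Let $f$ be a $k$-party function and let $n\geq 2$. Define a $(k+1)$-party function $f'$ as follows. For $i\le k$, the $i$-th input is a list in $\calX_i^n$, and the last input is an index $z\in[n]$. Write $x^z$ for the $k$-tuple formed by the $z$-th entries of the lists. The value of $f'$ is $f(x^z)$.

\begin{claim}\label{claim:more}
$\Dcc(f')\le\Dcc(f)$ and $\disc(f')^2\le\disc(f)+1/n$.
\end{claim}

\begin{proof}
The first $k$ players see $z$, so they can run a protocol for $f$ on $x^z$. For the second inequality, let $\mu$ attain $\disc(f)$. Draw $x^1,\ldots,x^n$ independently from $\mu$, and draw $z$ uniformly. A cylinder intersection for $f'$ has the form $C\cdot\varphi^z$. Here $C$ does not depend on $z$, and for each $z$ the function $\varphi^z$ is a $k$-party cylinder intersection in the lists. By Cauchy--Schwarz,
\[\Big|\E\big[(-1)^{f'}C\varphi^z\big]\Big|^2\le\frac1n+\max_{z\ne z'}\Big|\E\big[(-1)^{f(x^z)+f(x^{z'})}\varphi^z\varphi^{z'}\big]\Big|.\]
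Once every tuple other than $x^z$ is fixed, $(-1)^{f(x^{z'})}$ is a constant and $\varphi^z\varphi^{z'}$ is a cylinder intersection in $x^z$. So the maximum is at most $\disc(f)$.
\end{proof}

For constant $n$, the table of $f'$ has size polynomial in that of $f$. Thus Theorem~\ref{thm:main} for $k$ players and parameter $\delta^2/2$ implies the theorem for $k+1$ players and parameter $\delta$, on taking $n=\lceil2/\delta^2\rceil$. Induction on $k$ completes the proof. \qed

\subsection{Proof of Corollary~\ref{cor}}

Suppose that such a $\Phi$ exists. By Fact~\ref{fact:disc}, $\mathsf M$ is bounded on the family of all $k$-party functions with $\Dcc(f)\le7$. Hence $\Phi\le b$ on this family, for some constant $b$. In turn, $\mathsf M\le b'$ on the family of all functions with $\Phi(f)\le b$, for some constant $b'$.

Put $\delta:=2^{-b'-3}$. If $\disc(f)\le\delta$, then $\mathsf M(f)>b'$ by Fact~\ref{fact:disc}, and so $\Phi(f)>b$. Comparing $\Phi(f)$ with $b$ therefore separates the two cases of Theorem~\ref{thm:main} in polynomial time, and $\mathsf P=\NP$. For the last assertion, a parameter lying between $\mathsf M$ and $h(\mathsf M)$ is bounded exactly when $\mathsf M$ is. \qed

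\section{Concluding Remarks}

Theorem~\ref{thm:main} rules out any approximation guarantee that depends only on the optimum. We end with two extensions and with what they leave open.

\begin{enumerate}
\item The gap can be made to grow with the table size $T$, although slowly. Take $k=3$. For a formula of size $n$, apply Theorem~\ref{thm:lc} with the largest $t$ satisfying $7^t\le\sqrt{\log\log n}$. Then $K$ and $m$ are $(\log n)^{o(1)}$, so $T=n^{O(\log\log\log n)}$, while $\eps=(\log\log n)^{-\Omega(1)}$. Consequently, unless 3SAT can be solved in time $n^{O(\log\log\log n)}$, no polynomial-time algorithm distinguishes $\Dcc(f)\le7$ from $\disc(f)\le(\log\log T)^{-\Omega(1)}$. In the latter case $\Dcc$, $\Ncc$ and $\Rcc$ are all $\Omega(\log\log\log T)$. We do not know whether it is hard to distinguish constant cost from cost $\Omega(\log T)$.

\item The protocol in Claim~\ref{claim:complete} does not need interaction. Bob can also write his coordinate, or $\bot$, and the three messages determine the answer. So the first case of Theorem~\ref{thm:main} can be strengthened to include a deterministic simultaneous protocol of nine bits, whose referee sees no input. Hardness therefore extends to every model that can simulate such protocols at constant cost and whose cost tends to infinity as the discrepancy tends to zero. We have not tried to find the least $c$ for which deciding $\Dcc(f)\le c$ is $\NP$-hard.
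\end{enumerate}

\end{document}
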